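\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\uL}{\underline L}
\newcommand{\w}{\mathsf w}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\hb}{\hat b}

\title[Global dynamics of critical waves]{Classification of the global dynamics of radial energy-critical waves in space dimensions $N\geq 6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the radial focusing energy-critical wave equation in dimensions $N\geq6$, the $k$-equivariant wave maps equation for $k\geq2$, and the radial Yang--Mills equation. By the soliton resolution, a global solution splits into decoupled bubbles and a radiation, with signs and scales that are left undetermined. We determine them for all global solutions whose data are regular and decay near spatial infinity, whatever their size, their radiation and their number of bubbles. At most one scale has a finite positive limit. The larger bubbles expand like $t(\log t)^{-\alpha}$, with explicit exponents and constants, the smaller ones collapse at explicit rates, and all relative signs but one are forced. We also show that logarithmic expansion occurs for open sets of smooth wave maps and Yang--Mills fields. The classification rests on pointwise bounds for derivatives of the solution, deduced from a Liouville theorem for linearized waves without incoming radiation.
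\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the behaviour as $t\to+\infty$ of radial solutions of
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u=|u|^{\frac4{N-2}}u,\qquad x\in\R^N,\quad N\geq6,
\end{equation}
and of the quadratic equation $\partial_t^2u-\Delta u=u^2$ on $\R^6$. These equations and two geometric models can be written as
\begin{equation}\label{eq}
\partial_t^2\psi-\partial_r^2\psi-\frac1r\partial_r\psi+\frac{f(\psi)}{r^2}=0 .
\end{equation}
A \emph{vacuum} is a zero $\ell$ of $f$ with $f'(\ell)=k^2$. A \emph{bubble} is one of the following solutions of $q''=f(q)$.
\begin{itemize}
\item[(NLW)] $k=\frac{N-2}2$, $\psi=r^ku$, and $f=k^2\psi-|\psi|^{2/k}\psi$, or $f=4\psi-\psi^2$ in the quadratic case. The bubbles are $\pm a(2\cosh y)^{-k}$ with $a=(N(N-2))^{k/2}$. Only the sign $+$ occurs in the quadratic case.
\item[(WM)] $k\geq2$ is an integer and $f=\frac{k^2}2\sin2\psi$. The bubbles are $n\pi\pm2\arctan e^{ky}$, and $a=2$.
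\item[(YM)] $k=2$ and $f=2\psi(\psi^2-1)$. The bubbles are $\pm\tanh y$, and $a=2$.
\end{itemize}
Thus $k=2$ or $k\geq\frac52$. The functions $q(\log\frac r\lambda)$ are stationary solutions of \eqref{eq}, and there are signs $\varsigma^\pm$ such that
\begin{equation}\label{tail}
q(y)-q(\pm\infty)=\varsigma^\pm a\,e^{-k|y|}\big(1+O(e^{-2|y|})\big),\qquad y\to\pm\infty .
\end{equation}
This expansion can be differentiated. The square of the energy norm is $\int(\psi_t^2+\psi_r^2+\psi^2/r^2)\,r\,dr$.

\subsection{Background on the soliton resolution}

The following theorem is due to Duyckaerts, Kenig and Merle \cite{DKM} for odd $N$, to Collot, Duyckaerts, Kenig and Merle \cite{CDKM} for both equations in dimension $6$, and to Jendrej and Lawrie \cite{JL2,JL3} for (WM) and for all $N$. For (YM), it is stated in remarks of \cite{CDKM,JL2} as a consequence of the same proofs.

\begin{theorem}[Soliton resolution]\label{T:res}
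Let $\psi$ be a finite energy solution of \eqref{eq} on $[0,\infty)$. For \textup{(NLW)}, assume that its energy norm is bounded. There exist a vacuum $\ell$, an integer $J\geq0$, bubbles $q_1,\dots,q_J$ with $q_1(+\infty)=\ell$ and $q_{j+1}(+\infty)=q_j(-\infty)$, continuous scales $\lambda_J(t)\ll\dots\ll\lambda_1(t)\ll t$, and a finite energy solution $\psi_L$ of \eqref{eq} with $f(\psi)$ replaced by $k^2\psi$, such that
\[
(\psi,\partial_t\psi)=\Big(\ell+\sum_{j=1}^J\Big[q_j\Big(\log\frac r{\lambda_j(t)}\Big)-q_j(+\infty)\Big],\,0\Big)+(\psi_L,\partial_t\psi_L)+o(1)
\]
in the energy norm as $t\to\infty$.
\end{theorem}

\subsection{Background on the behaviour of the scales}

Theorem \ref{T:res} does not say which signs and scales are possible. For the corresponding heat flows, this question was answered by Kim and Merle \cite{KM} for $k>2$; see \cite{JK} for $k=2$ and \cite{dPMW} for the construction of towers. For waves, the answers known to us concern special classes of solutions.

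\emph{Solutions without radiation.} Jendrej \cite{Je} constructed two-bubbles, and Jendrej and Lawrie \cite{JL1} described the wave maps at the two-bubble energy. Hwang and Kim \cite{HK} constructed towers of any length for (WM) with $k\geq3$. See also \cite{JZZ} for a rigidity result on multi-bubbles in dimension $5$.

\emph{One bubble with a prescribed radiation.} Global solutions of this kind were built in \cite{DK,Pi}. In \cite{DK}, where $N=3$, a continuum of rates occurs. A finite list of laws should therefore require some assumption beyond finite energy.

\emph{Finite time blow-up.} The rate $(T-t)|\log(T-t)|^{-1/(2k-2)}$ was predicted for (YM) in \cite{BOS}, and obtained for an open set of data by Rapha\"el and Rodnianski \cite{RR}. Blow-up with a smooth radiation is excluded for (WM) in \cite{JYZ}.

\subsection{Main results and ideas of proofs}

We assume that, for large $r$, the data $(\psi_0,\psi_1)$ are of class $C^2\times C^1$ and satisfy
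\begin{equation}\label{data}
\sum_{i\leq2}|(r\partial_r)^i(\psi_0-\ell)|+\sum_{i\leq1}|(r\partial_r)^i(r\psi_1)|\lesssim r^{-\beta}\quad\text{for some }\beta>1.
\end{equation}
On bounded sets we require only finite energy. Compactly supported perturbations of a vacuum or of a soliton satisfy \eqref{data}.

For $j\geq2$, let $\iota_j=\varsigma_j^+\varsigma_{j-1}^-$. The value $\iota_j=+1$ corresponds to an attraction between $q_j$ and $q_{j-1}$. It means equal signs for (NLW) and opposite orientations for (WM), and it is automatic for (YM). Let
\[
M=\int_\R e^{2y}q'(y)^2dy,\qquad \kappa=\frac{k^2a^2}{2M}.
\]
One finds $\kappa=\frac{15}2$ for $N=6$, $\kappa=3$ for (YM), and $\kappa=\frac{k^2}\pi\sin\frac\pi k$ for (WM). Define $\alpha_1=\frac1{2k-2}$, $c_1=(\alpha_1/\kappa)^{\alpha_1}$, $c'_0=1$ and, if $k>2$,
\begin{gather*}
(k-2)\alpha_j=1+k\alpha_{j-1},\qquad \kappa c_j^{k-2}=\alpha_jc_{j-1}^k,\\
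\gamma_i=\Big(\frac k{k-2}\Big)^i-1,\qquad 4\kappa(c'_i)^{k-2}=\gamma_i(\gamma_i+1)(c'_{i-1})^k .
\end{gather*}

\begin{theorem}[Classification of global solutions]\label{T:main}
Let $\psi$ be as in Theorem \ref{T:res}, with $J\geq1$, and assume \eqref{data}.
\begin{enumerate}
\item If $k=2$, then either $\lambda_1(t)\to\lambda_\infty\in(0,\infty)$ or
\[
\lambda_1(t)\sim\sqrt{\frac2\kappa}\,\frac t{\sqrt{\log t}} .
\]
For $2\leq j\leq J$, one has $\iota_j=+1$ and $\displaystyle\log\lambda_j(t)\sim-2\sqrt\kappa\int^t\frac{ds}{\lambda_{j-1}(s)}$.
\item If $k>2$, there exists $J_0\in\{0,\dots,J\}$ with the following properties.
\begin{itemize}
\item For $j\leq J_0$, $\lambda_j(t)\sim2c_j\,t\,(\log t)^{-\alpha_j}$. Moreover $\iota_j=-1$ for $2\leq j\leq J_0$.
\item If $J_0<J$, then $\lambda_{J_0+1}(t)\to\lambda_\infty\in(0,\infty)$.
\item For $j=J_0+1+i\leq J$ with $i\geq1$, one has $\iota_j=+1$ and $\lambda_j(t)\sim c'_i\,\lambda_\infty\,(t/\lambda_\infty)^{-\gamma_i}$.
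\end{itemize}
\end{enumerate}
\end{theorem}

At leading order, the scales thus depend on the solution only through $J$, $J_0$ and $\lambda_\infty$. The next result shows that the expanding regime exists and is stable.

\begin{theorem}[Stable expansion]\label{T:exist}
Consider \textup{(WM)} or \textup{(YM)}. Every neighbourhood of a soliton in the energy space contains smooth data, equal to a vacuum outside a ball, whose solution is global and satisfies $J=1$ and
\[
\lambda_1(t)\sim2c_1\,t\,(\log t)^{-\frac1{2k-2}}.
\]
The same holds for all smooth data that equal this vacuum outside the same ball and are close enough to the former in the energy norm.
\end{theorem}

\begin{remark}
Let $N=6$, and measure scales as in \cite{CDKM}, with respect to $W=(1+|x|^2/24)^{-2}$. All bubbles then have the same sign. The largest scale converges or is equivalent to $t/\sqrt{90\log t}$, and $\log\lambda_j\sim-\sqrt{5/4}\int^t\lambda_{j-1}^{-1}$ for $j\geq2$. The last constant is that of the two-bubble of \cite{Je}.
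\end{remark}

\begin{remark}
Theorem \ref{T:main} gives necessary conditions. We do not prove that every pattern in the list is realized by data satisfying \eqref{data}. For (NLW), we keep the boundedness assumption of Theorem \ref{T:res}.
\end{remark}

The laws come from the following system for $\mu_j=\lambda_j/2t$, in the time $\tau=\log t$:
\[
\mu_j(\mu_j''+\mu_j')\approx\kappa\iota_j(\mu_j/\mu_{j-1})^k\quad(j\geq2),\qquad \mu_1(\mu_1''+\mu_1')\approx-\kappa\mu_1^{2k}.
\]
The interaction between two bubbles is well known \cite{Je,DKM,CDKM,JL2}. The term $\mu_1^{2k}$ describes the repulsion of the largest bubble by its mirror image in the light cone. The difficulty is that these forces can be exponentially small, while the radiation may have a large energy. In \cite{CDKM} the system is obtained up to errors $o(1)$. This suffices to exclude collisions, but not to find rates.

\subsection{Novelties}

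We never estimate the energy of the remainder. We work with $\partial_t\psi$ and $(t\partial_t+r\partial_r)\psi$, which solve the linearized equation exactly. Assumption \eqref{data} implies that, at every scale, they carry no incoming radiation. A Liouville theorem then shows that they are bounded pointwise by the logarithmic speeds of the bubbles, and close to the corresponding zero modes. As a result, the errors in the modulation equations are small \emph{relative to the unknown speeds}. The negative eigenvalue present for (NLW) needs no special treatment.

Several ingredients are borrowed. Integration along characteristics goes back to \cite{CT}. The doubling lemma is from \cite{PQS}. Proving weighted linear bounds by rescaling and a Liouville theorem is customary in gluing constructions such as \cite{dPMW}. The variable $y$ of the frame $\nu=1$ below is the one in which solitons become self-similar solutions \cite{Co,RR}.

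\section{Preliminaries}

\subsection{Notations and modulation}

In Sections 2 and 3, $\psi$ is as in Theorem \ref{T:main}. The energy norm controls the uniform norm. Moreover $\psi_L(t)$ tends to $0$ uniformly, and in energy on $\{r\leq t/2\}$. Hence $\psi$ is bounded, and
\begin{equation}\label{res}
\Big\|\psi-\ell-\sum_j\Big[q_j\Big(\log\frac r{\lambda_j}\Big)-q_j(+\infty)\Big]\Big\|_{L^\infty}+\|\partial_t\psi\|_{L^2(r\leq t/2,\,rdr)}\longrightarrow0 .
\end{equation}
Let $\theta=2/k$ and $k'=k-\frac14$, so that $k'(1+\theta)>k$. For a bubble $q$ and $|g|\leq1$, set $R(g)=f(q+g)-f(q)-f'(q)g$. In all the models,
\begin{equation}\label{nonlin}
|f'(q)-k^2|\lesssim e^{-2|y|},\qquad |R(g)|\lesssim\min\big(|g|^{1+\theta},\,e^{(k-2)|y|}g^2\big).
\end{equation}
We write
\[
\sigma=t-r,\quad \tau=\log t,\quad \rho=\frac rt,\quad L=\partial_t+\partial_r,\quad \uL=\partial_t-\partial_r,\quad S=t\partial_t+r\partial_r .
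\]

We use two \emph{frames}, indexed by $\nu\in\{0,1\}$. If $\nu=0$, we set $y=\log r$. If $\nu=1$, we define $y<0$ by $\rho=1/\cosh y$. A dot denotes $\partial_\tau$ at fixed $y$. Equation \eqref{eq} reads
\begin{equation}\label{slice}
\psi_{yy}-f(\psi)=\rho^2(\ddot\psi-\dot\psi)-2\nu h\,\dot\psi_y,\qquad h=\rho^2(1-\rho^2)^{-1/2}.
\end{equation}
The main unknown is
\[
v=\sigma\partial_t\psi+\nu rL\psi .
\]
Thus $v=S\psi=\dot\psi$ if $\nu=1$, and $v=(1-\rho)\dot\psi$ if $\nu=0$. Along an outgoing ray $\{\sigma=\mathrm{const}>0\}$ one has $\frac d{dy}=r(1+2\nu r/\sigma)^{1/2}L$. A direct computation shows that the restriction $\Psi(y)$ of $\psi$ to such a ray solves
\begin{equation}\label{ray}
\Psi''-f(\Psi)=\E,\qquad \E:=2\sigma^{-1}r^{3/2}L(r^{1/2}v).
\end{equation}

Fix $Z_j\in C_c^\infty(\R)$ with $\int Z_jq_j'=1$. By \eqref{res} and the implicit function theorem, there are $C^1$ functions $y_j(\tau)$, defined for large $\tau$, such that
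\begin{equation}\label{ortho}
\int\big(\psi-q_j(y-y_j)\big)Z_j(y-y_j)\,dy=0
\end{equation}
and $\lambda_j\sim(2t)^\nu e^{y_j}$. We redefine $\lambda_j=(2t)^\nu e^{y_j}$, and set
\[
\mu_j=\frac{\lambda_j}{2t},\qquad \omega_j=\frac{dy_j}{d\tau}=\frac{d\log\lambda_j}{d\tau}-\nu .
\]
Differentiating \eqref{ortho} and using \eqref{res}, we obtain
\begin{equation}\label{omega}
\omega_j=-(1+o(1))\int\dot\psi\,Z_j(y-y_j)\,dy,\qquad \mu_j\omega_j\to0,\qquad \frac{d\lambda_j}{dt}\to0 .
\end{equation}
The number $\sigma_0$ below is chosen so large that $|d\lambda_j/dt|\leq1$ for $t\geq\sigma_0$.

\subsection{Absence of incoming radiation}

\begin{lemma}\label{L:apriori}
In both frames, $r|L\psi|+|\E|\lesssim1$ for $\sigma\geq\sigma_0$, if $\sigma_0$ is large.
\end{lemma}

\begin{proof}
For large $R$, the energy in $\{r\geq t+R\}$ is initially $O(R^{-2\beta})$. It is coercive and nonincreasing as long as $\psi-\ell$ is small there. A continuity argument gives $|\psi-\ell|\lesssim(r-t)^{-\beta}$ when $r-t$ is large. Let $\sigma_+=\max(\sigma,1)$. Since $\beta>1$, the integral of $|\psi-\ell|$ along the incoming ray from $(0,t+r)$ to $(t,r)$ is $O(\sigma_+)$.

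The function $\Phi=r^{1/2}(\psi-\ell)$ solves $\uL L\Phi=-r^{-3/2}\big(f(\psi)-\frac14(\psi-\ell)\big)$. Hence
\[
|\uL L\Phi|\lesssim r^{-3/2}|\psi-\ell|,\qquad |\uL L^2\Phi|\lesssim r^{-5/2}|\psi-\ell|+r^{-2}|L\Phi| .
\]
We integrate these two bounds in turn along the incoming ray, using \eqref{data} and, for the second one, difference quotients. For $t+r$ large, this gives
\[
|L\Phi|+r|L^2\Phi|\lesssim r^{-1/2}\min(1,\sigma_+/r).
\]
The lemma follows, since $2L(r^{1/2}\partial_t\psi)=(L^2+\uL L)\Phi$ and $2L(r^{1/2}S\psi)=\big((t+r)L^2+\sigma\uL L+L\big)\Phi$.
\end{proof}

The function $z=\sigma^{\nu-1}v$ equals $\partial_t\psi$ or $S\psi$. Therefore $w=r^{1/2}z$ solves
\begin{equation}\label{lin}
\uL Lw+\frac{k^2-\frac14}{r^2}\,w=-\frac V{r^2}\,w,\qquad V=f'(\psi)-k^2 .
\end{equation}
Let $p=(t,r)$. A point $p'=(t',r')$ lies in the past of $p$ when $d:=\sigma-\sigma'>0$ and $0<r'<r+d/2$. For such points we set
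\[
\Delta=\frac{(2r+d)^2}{rr'}\geq\max\Big(\frac{r+d}r,\frac{r+d}{r'}\Big).
\]
The retarded fundamental solution of the left-hand side of \eqref{lin} is
\[
\mathsf G=\sqrt{rr'}\int_0^\infty\sin((t-t')\xi)J_k(r\xi)J_k(r'\xi)\,d\xi .
\]
It vanishes unless $p'$ is in the past of $p$. Define $\zeta<1$ by $1+\zeta=(2r'-d)(2r+d)/(2rr')$. By Macdonald's formula \cite[6.672.1]{GR}, $\mathsf G=\frac12P_{k-1/2}(\zeta)$ for $|\zeta|<1$, and $\mathsf G$ is a constant multiple of $Q_{k-1/2}(-\zeta)$ for $\zeta<-1$. Here $P$ and $Q$ are Legendre functions. Hence $|\mathsf G|\lesssim1+\big|\log|1+\zeta|\big|$ for $\zeta\geq-2$, and $|\mathsf G|\lesssim|\zeta|^{-k-1/2}$ for $\zeta\leq-2$. The kernel $\mathcal K=r^{-1/2}(r')^{-3/2}\mathsf G$ then satisfies, for fixed $d$,
\begin{equation}\label{kernel}
\int|\mathcal K|\,\Delta^\alpha\,dr'\lesssim\frac1d\min\Big(\frac dr,\frac rd\Big)^{\frac12-\alpha},\qquad 0\leq\alpha<\tfrac12 .
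\end{equation}
To check this, take $r=1$ by scaling. If $d\leq1$, then $|1+\zeta|\approx|2-d/r'|$ and $\Delta\approx1/r'$, and the integral is $O(d^{-1/2-\alpha})$. If $d\geq1$, the region $r'\geq d/4$, where $|1+\zeta|\approx|2r'-d|$, contributes $O(d^{-3/2+\alpha})$. The region $r'\leq d/4$, where $|\zeta|\approx\Delta\approx d^2/r'$, contributes less.

Let $\chi(\sigma)$ increase smoothly from $0$ to $1$ on $[\sigma_1-R,\sigma_1]$, with $|\chi'|\lesssim1/R$. We always assume that $\sigma_1-R\geq\max(\sigma_0,\sigma_1/2)$, that $\sigma\geq\sigma_1+R$, and that $\sigma\leq2\sigma_1$ if $\nu=0$. We set
\[
T(p)=\frac{\sigma_1}{\sigma-\sigma_1}\min\Big(1,\frac r{\sigma-\sigma_1}\Big)^{1/2}.
\]

\begin{lemma}\label{L:duhamel}
If $\sigma_0$ is large, then $v$ is bounded on each strip $\{\sigma_0\leq\sigma\leq\sigma_2\}$, and
\begin{equation}\label{duhamel}
v(p)=-\sigma^{1-\nu}\int\mathcal K(p,p')\,(\chi Vz)(p')\,dp'+O(T(p)).
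\end{equation}
Assume moreover that $|v(p')|\leq\Lambda\,\Delta^{1/4}(\sigma/\sigma')^{1/4}$ for all $p'$ in the past of $p$ with $\sigma'\geq\sigma_1-R$. Then:
\begin{enumerate}
\item[(a)] $|\E(p)|\lesssim\min(1,r/\sigma)\,(\Lambda+T(p))$.
\item[(b)] For every $\eps>0$ there is $K$ such that $|v(p)|\leq\eps\Lambda+CT(p)$, provided that $\sigma\geq K$ and that either $\min_j|\log(r/\lambda_j(t))|\geq K$ or $r\geq K(\sigma-\sigma_1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying \eqref{lin} by $\chi$ creates the source $2\chi'Lw$. By Lemma \ref{L:apriori} and \eqref{kernel}, its contribution to $v$ is $O(T)$. This is \eqref{duhamel}, once Duhamel's formula is justified.

Let $z_\eta=(\psi(t+\eta)-\psi(t))/\eta$. This function is bounded, has finite energy, and satisfies $|L(r^{1/2}z_\eta)|\lesssim r^{-3/2}$. It solves \eqref{lin} with a bounded potential $V_\eta$ that tends to $0$ as $r\to0$, uniformly for $\eta\leq1$ and $\sigma\leq\sigma_2$. For a fixed cutoff, Duhamel's formula gives
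\[
|\chi z_\eta|\leq C+\int|\mathcal K||V_\eta||\chi z_\eta| .
\]
If $B$ is large, then $\int|\mathcal K||V_\eta|e^{-Bd}\leq\frac12$ by \eqref{kernel}. Indeed, either $V_\eta$ is small, or $\Delta$ is large, or $r$ is bounded from below. Thus $e^{-B\sigma}\chi z_\eta$ is bounded for $\sigma\leq\sigma_2$, uniformly in $\eta$. After increasing $\sigma_0$, it follows that $\partial_t\psi$ and $S\psi=\sigma\partial_t\psi+rL\psi$ are bounded on strips. Formula \eqref{duhamel} follows by passing to the limit in the difference quotients for translations and dilations.

For (a), integrate \eqref{lin} along the incoming ray from $\sigma'=\sigma_1$ to $p$. On this ray $r'=r+d/2$ and $\Delta=4r'/r$. Using Lemma \ref{L:apriori} at the starting point, we find
\begin{equation}\label{char}
|\E(p)|\lesssim\min\Big(1,\frac r\sigma\Big)T(p)+\frac1\sigma\int_{\sigma_1}^\sigma\Big(\frac r{r'}\Big)^{3/2}|v(p')|\,d\sigma' ,
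\end{equation}
and (a) follows.

For (b), \eqref{kernel} gives $\int|\mathcal K|\Delta^{3/8}(\sigma/\sigma')^{1/2}\lesssim1$. So the points with $\Delta\geq D$ or $\sigma'\leq\sigma/D$ contribute $O(D^{-1/8}\Lambda)$ to \eqref{duhamel}. At the other points, $r'/r\in[1/D,D]$ and $t-t'\leq Dr$. Under the first alternative, \eqref{res} and \eqref{omega} show that $V$ is small there if $K$ is large. Under the second alternative, $d\leq2r/K$, and \eqref{kernel} gains a factor $K^{-1/4}$.
\end{proof}

\subsection{The linearized equation around a bubble}

\begin{proposition}[Liouville theorem]\label{P:liouville}
Let $z$ be a continuous solution on $\R\times(0,\infty)$ of
\[
z_{tt}-z_{rr}-r^{-1}z_r+r^{-2}f'(q(\log r))z=0 .
\]
Assume that $|z|\lesssim1+r^{-1/8}$ and that $\sup_t|L(r^{1/2}z)|\to0$ as $r\to\infty$. Then $z$ is a constant multiple of $q'(\log r)$.
\end{proposition}

\begin{proof}
Fix $\xi\neq0$ and a small $\eps$. Let $w$ be the convolution in time of $r^{1/2}z$ with a Schwartz function whose Fourier transform is supported in $(\xi-\eps,\xi+\eps)$. Then $w_{tt}-w_{rr}+Pw=0$, where $P(r)=r^{-2}(f'(q)-\frac14)$. Let $\|\cdot\|$ be the supremum in $t$. Constants may depend on $\xi$. Bernstein's inequalities give $\|w\|\lesssim\|w_t\|$ and $\|(\partial_t-i\xi)w\|\lesssim\eps\|w\|$.

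Let $n(r)=\|Lw(r)\|+\|\uL w(r)\|$. We integrate along characteristics and use $|P|\lesssim r^{-2}$. Gronwall's lemma gives $n(r)\lesssim n(R)$ for $r\geq R\geq1$. Integrating from infinity, where $Lw$ vanishes, we deduce
\begin{equation}\label{out}
\|Lw(R)\|\leq Cn(R)/R,
\end{equation}
with $C$ independent of $R$ and $\eps$. Fix $R>3C$.

On $(0,R]$ we have $w_{rr}-Pw+\xi^2w=O(\eps\|w(r)\|)$ and $|w|\lesssim r^{3/8}$. The homogeneous equation has real solutions $\varphi\sim r^{1/2+k}$ and $\tilde\varphi\sim r^{1/2-k}$ as $r\to0$. The operator $F\mapsto\tilde\varphi\int_0^r\varphi F+\varphi\int_r^R\tilde\varphi F$ is bounded on $r^{3/8}L^\infty(0,R)$. Hence, for small $\eps$, there is a bounded function $A(t)$ such that $w=A(t)\varphi+O_R(\eps\|A\|)$ in this space, and also in $C^1$ at $r=R$. At $r=R$ we obtain
\[
Lw=A\,(i\xi\varphi+\varphi')+O_R(\eps\|A\|),\qquad \uL w=A\,(i\xi\varphi-\varphi')+O_R(\eps\|A\|).
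\]
Since $\varphi$ is real, the two coefficients have the same nonzero modulus. Thus $n(R)\leq3\|Lw(R)\|$ for small $\eps$, and \eqref{out} forces $w=0$.

The time spectrum of the bounded function $z(\cdot,r)$ is therefore contained in $\{0\}$, so $z$ does not depend on $t$. Any solution of $z_{yy}=f'(q)z$ that is not a multiple of $q'$ grows like $e^{k|y|}$, which is excluded.
\end{proof}

\begin{lemma}\label{L:ode}
There is $C>0$ with the following property. Let $x_-\leq-C$ and $x_+\geq C$, and let $\mathsf m>0$ satisfy $\mathsf m(x)\leq e^{k'|x-x'|}\mathsf m(x')$. Assume that, on $[x_-,x_+]$,
\[
|g''-f'(q_j)g|\leq C^{-1}|g|+\mathsf m,\qquad |g(x_\pm)|\leq\mathsf m(x_\pm),\qquad \Big|\int gZ_j\Big|\leq\mathsf m(0).
\]
Then $|g|\leq C\mathsf m$.
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $C\to\infty$, and normalize each of them at a maximum point of $|g|/\mathsf m$. A subsequence converges locally uniformly to a nonzero function that is $O(e^{k'|x|})$. Either it solves $g''=f'(q_j)g$ on $\R$ and is orthogonal to $Z_j$, or it solves $g''=k^2g$ on $\R$ or on a half-line at whose endpoint it vanishes. Since $k'<k$, each case is impossible.
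\end{proof}

\section{Proof of the classification}

\subsection{Setting of the proof}

Let $\lambda_0(\sigma)=\sigma$ and $\delta=\frac1{30}$. For $0\leq m\leq J$, define
\[
\w_m=\max\Big(1,\frac{\lambda_m(\sigma)}r\Big)^{1/8}\ (\nu=1),\qquad
\w_m=\max\Big(1,\frac{\lambda_m(\sigma)}r,\frac r{\sigma^{1-\delta}}\Big)^{1/8}\ (\nu=0),
\]
and
\[
\N_m(\tau)=\sup_{\{\sigma=e^\tau\}}\frac{|v|}{\w_m}.
\]
By Lemma \ref{L:duhamel}, $\N_m$ is locally bounded. Since $\lambda_m$ is $1$-Lipschitz, $\w_m(p')\lesssim\Delta^{1/8}\w_m(p)$ on the domain of integration in \eqref{duhamel}.

\begin{definition}
A \emph{window of level $m$} consists of sequences $\tau_n\to\infty$ and $b=b_n>0$ of one of the following three types.
\begin{itemize}
\item[(F)] $\nu=1$, $b\to\infty$, and $\N_m\lesssim b$ for $|\tau-\tau_n|\leq L_n/b$, where $1\ll L_n\ll b$.
\item[(S)] $\nu=1$, $e^{-c\tau_n}\leq b\lesssim1$, and $\N_m(\tau)\lesssim b\,e^{c|\tau-\tau_n|}$ for all $\tau\geq\log\sigma_0$, where $0<c\leq\frac1{10}$.
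\item[(S$_0$)] $\nu=0$, and the bounds of (S) hold with $c\leq\frac\delta{10}$. In addition, $\lambda_m=t^{o(1)}$, $\lambda_{m-1}=t^{1-o(1)}$, and $|v|\lesssim1$ for $r\geq\lambda_m$. If $k=2$, we also require $|\psi-q_m(+\infty)|\lesssim t^{-1/10}$ for $r\approx t^{1-\delta}$.
\end{itemize}
Set $\hb=\max(1,b)$ and $I_n=\{|\tau-\tau_n|\leq A/\hb\}$, where $A$ is fixed but arbitrary. If $m<J$, we require that the inner bubbles be negligible: for all $A$ and $C$, uniformly on $I_n$,
\begin{equation}\label{inner}
v=o(b\,\w_m)\ \text{ for }r\leq C\lambda_{m+1},\qquad \Big(\frac{\lambda_{m+1}}{\lambda_m}\Big)^k=o(\mu_m^2b\hb)\ \text{ if }m\geq1 .
\end{equation}
The \emph{active} indices are $1,\dots,m$ in types (F) and (S), and $m$ alone in type (S$_0$).
\end{definition}

Until the end of Subsection \ref{S:system}, we fix a window, and constants may depend on $A$. By \eqref{omega}, $|\omega_j|\lesssim b$ on $I_n$ for every active $j$, and $\omega_j=o(b)$ if $\mu_j\hb$ is bounded from below. For active $j$, let
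\[
R_+=\min(\lambda_{j-1},\sigma/\hb)\ \text{ in types (F) and (S)},\qquad R_+=\sigma^{1-\delta}\ \text{ in type (S$_0$)}.
\]
We apply Lemma \ref{L:duhamel} with the following cutoffs. In type (F), $R\approx\sigma-\sigma_1\approx L_n'\sigma/b$, where $L_n'\ll L_n$ tends to infinity as slowly as we wish. In type (S), $\sigma_1=2R=2\sigma_0$. In type (S$_0$), $R\approx\sigma-\sigma_1\approx\sigma/4$. In each case, for $\log\sigma\in I_n$,
\begin{equation}\label{tailbound}
T=o(b\,\w_m),\qquad\text{and}\qquad T\lesssim b\,(r/R_+)^{1/8}\ \text{ if }r\leq R_+ .
\end{equation}

\subsection{Estimates on $v$}

\begin{proposition}\label{P:v}
The following statements hold uniformly on $I_n$.
\begin{enumerate}
\item $v=o(b\,\w_m)$ along every sequence of points with $\log\sigma\in I_n$ such that either $\min_j|\log(r/\lambda_j(t))|\to\infty$ or, in type \textup{(F)}, $rb/\sigma\to\infty$.
\item If $j$ is active and $\mu_j\hb\lesssim1$, then, for $|t'-t|\lesssim\lambda_j(t)$ and $r\approx\lambda_j(t)$,
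\[
v(t',r)=-\omega_j(\tau)\,q_j'\big(\log(r/\lambda_j(t))\big)+o(b).
\]
\item $\N_m\leq C\max_{j\text{ active}}|\omega_j|+o(b)$, where $C$ does not depend on the window.
\end{enumerate}
\end{proposition}

\begin{proof}
Point (1) follows from Lemma \ref{L:duhamel}(b) and \eqref{tailbound}.

For (2), take any sequence of times in $I_n$, center $v/b$ at these times and rescale it by $\lambda_j$. The window then exhausts $\R\times(0,\infty)$. The kernel $\mathcal K(p,\cdot)$ is a translate and a dilate of a fixed integrable function, so it depends continuously on $p$ in $L^1$. By \eqref{kernel}, \eqref{duhamel} and \eqref{tailbound}, $v/b$ is within $o(1)$ of an equicontinuous family on compact sets. By \eqref{res} and \eqref{omega}, every limit solves the linearized equation around $q_j$. It is $O(1+r^{-1/8})$, and Lemma \ref{L:duhamel}(a) shows that $|L(r^{1/2}\,\cdot\,)|\lesssim r^{-1/2}$ for $r\geq1$. Proposition \ref{P:liouville} applies, and \eqref{omega} identifies the constant.

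For (3), choose points where the supremum defining $\N_m$ is almost attained, and extract a subsequence. If neither (1) nor (2) applies, these points stay near an inactive bubble. For an inner bubble we use \eqref{inner}. An outer one can occur only in type (S$_0$), and then $|v|/\w_m\lesssim t^{-\delta/9}=o(b)$.
\end{proof}

\begin{lemma}[Decay between two bubbles]\label{L:neck}
Let $j$ be active, with $\mu_j\hb\to0$. Let $\log\sigma_*\in I_n$, and evaluate $\lambda_j$ and $R_+$ at $\sigma_*$. For $r\leq R_+$ and $0\leq\sigma_*-\sigma\lesssim r$, with $\sigma\geq\sigma_*/2$,
\[
|v|+\frac\sigma r|\E|\lesssim b\,\Big[\Big(\frac{\lambda_j}r\Big)^{1/4}+\Big(\frac{\lambda_j}r\Big)^{1/8}+\Big(\frac r{R_+}\Big)^{1/8}\Big].
\]
\end{lemma}

\begin{proof}
Let
\[
\w^*=\Big(\frac{\lambda_j}r+\frac{r+\sigma_*-\sigma}{R_+}\Big)^{1/8}.
\]
This weight also satisfies $\w^*(p')\lesssim\Delta^{1/8}\w^*(p)$. Let $\Lambda$ be the supremum of $|v|/\big(b\,\w_m\w^*(\sigma_*/\sigma)^{1/10}\big)$ over the part of the window where $\sigma\leq\sigma_*$. It is finite, since $\w^*$ is bounded from below.

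Where $\w^*\geq\eps_1$, the quotient is $O(1/\eps_1)$. Consider a point with $\w^*\leq\eps_1$. There $|t-\sigma_*|\lesssim\eps_1^8R_+$. Since $|\omega_j|\lesssim\hb$ and $\lambda_{j-1}$ is Lipschitz, we obtain $\eps_1^{-8}\lambda_j(t)\lesssim r\lesssim\eps_1^8\lambda_{j-1}(t)$. If $\eps_1$ is small, Lemma \ref{L:duhamel}(b) and \eqref{tailbound} bound the quotient at this point by $\Lambda/2+C$. Hence $\Lambda\lesssim1$. This is the bound on $v$, and Lemma \ref{L:duhamel}(a) gives the bound on $\E$.
\end{proof}

\subsection{System of equations for the scales}\label{S:system}

In the frame $\nu=1$, set
\[
\iota_1=-1,\qquad G_1=\mu_1^{2k-2},\qquad G_j=\mu_j^{k-2}\mu_{j-1}^{-k}\quad(j\geq2).
\]
In the frame $\nu=0$, set $G_j=0$.

\begin{proposition}\label{P:force}
Let $j$ be active, with $\mu_j\hb\to0$. Then $G_j\lesssim b\hb$ on $I_n$. After extraction, the limits
\[
\tilde\omega_j(s)=\lim_n\frac{\omega_j(\tau_n+s/\hb)}b,\qquad \tilde G_j(s)=\lim_n\frac{G_j(\tau_n+s/\hb)}{b\hb}
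\]
exist locally uniformly on $\R$, and
\begin{equation}\label{limit}
\tilde\omega_j'+\Big(\lim_n\frac b\hb\Big)\tilde\omega_j^2+\Big(\lim_n\frac{2\nu-1}\hb\Big)\tilde\omega_j=\kappa\iota_j\tilde G_j .
\end{equation}
\end{proposition}

\begin{proof}
We argue by descending induction on $j$, and drop the index $j$ from $q$, $\mu$, $\omega$, $\iota$ and $G$. Let $x=y-y_j(\tau)$ and $U=\mu^2G$. On $I_n$, the quantities $\mu$, $U$ and $R_+$ vary by bounded factors. Let $K$ be a large parameter. We write $\eps_K$ for any quantity such that $\lim_{K\to\infty}\limsup_n\sup_{I_n}|\eps_K|=0$.

Let $Y$ be the value of $\log R_+-\nu\tau$ at $\tau_n$, and let $y_+=Y-K$. Choose $y_-$ independent of $\tau$, with $y_-\geq y_{j+1}+K$ on $I_n$ if $j<J$, and such that, for fixed $K$,
\begin{equation}\label{yminus}
e^{-k(y_j-y_-)}=o(\mu^2b\hb).
\end{equation}
For $j=m$ this is possible by \eqref{inner}. For $j<m$ it is possible because $(\mu_{j+1}/\mu_j)^k=\mu_{j+1}^2G_{j+1}\lesssim\mu_{j+1}^2b\hb$, by induction.

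Let $g=\psi-q(x)$. By \eqref{res}, $g=\eps_K$ on $[y_-,y_+]$. Let $\delta_+=\sup_{[y_+-1,y_+]}|g|$ and
\[
\mathsf b=e^{-x/4}+e^{-x/8}+e^{(y-Y)/8}.
\]
By Lemma \ref{L:neck}, $|\dot\psi|\lesssim b\,\mathsf b$ on $[y_-,y_+]$.

\medskip\noindent\textbf{Step 1.} \emph{Size of $g$.} Set
\[
g_1=\delta_+e^{-k'(y_+-y)},\qquad g_2=e^{-k'(y-y_-)},\qquad g_3=\mu b\,e^x\mathsf b,
\]
and let $D$ be the value of $g_1+g_2+g_3$ at $x=0$. We claim that
\begin{equation}\label{gbound}
|g|\lesssim g_1+g_2+g_3\ \text{ on }[y_-,y_+],\qquad g=o(D)\ \text{ for bounded }x .
\end{equation}
Fix $\tau\in I_n$. Let $\Psi$ be the restriction of $\psi$ to the ray $\sigma=e^\tau$, and let $g^\sharp=\Psi-q(x)$. The point of the ray with coordinate $y$ is reached from $(\tau,y)$ by increasing $\tau$ by $-\log(1-\rho)$ if $\nu=1$, and by $\log(1+\rho)$ if $\nu=0$. Lemma \ref{L:neck} therefore gives $|g^\sharp-g|+|\E|\lesssim g_3=\eps_K$. By \eqref{ray},
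\[
(g^\sharp)''-f'(q)g^\sharp=R(g^\sharp)+\E .
\]
In view of \eqref{nonlin} and \eqref{ortho}, Lemma \ref{L:ode} yields the first bound in \eqref{gbound}.

For bounded $x$, Proposition \ref{P:v}(2) gives $g^\sharp-g=-2\mu\omega e^xq'+o(\mu b)$. Since $\E=\frac r\sigma(2rL+1)v$, it also shows that $(\mu b)^{-1}\big(\E+2\mu\omega e^x(2q''+q')\big)$ tends weakly to $0$. Now
\[
(\partial_x^2-f'(q))(e^xq')=e^x(2q''+q').
\]
Hence, after extraction, $g/D$ converges locally uniformly to a solution of the homogeneous equation. The limit is $O(e^{k'|x|})$ and orthogonal to $Z_j$, so it vanishes. This proves \eqref{gbound}.

\medskip\noindent\textbf{Step 2.} \emph{The outer end.} We claim that, on $[y_+-1,y_+]$,
\begin{equation}\label{outer}
e^{-kx}g=\varsigma_j^+a\,\iota\,U+\eps_K\,(U+\mu^2b\hb).
\end{equation}

In type (S$_0$), we have $e^{-kx}=t^{-k(1-\delta)+o(1)}$ and $\mu^2b\geq t^{-2-c-o(1)}$. This suffices if $k\geq\frac52$. If $k=2$, we use in addition that $|g|\lesssim t^{-1/10}$.

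In types (F) and (S) with $j\geq2$, \eqref{res} gives $g=q_{j-1}(y-y_{j-1})-q_{j-1}(-\infty)+o(1)$. By \eqref{tail}, this produces the main term. The error $o(1)$ is admissible because, for fixed $K$, we have $e^{-kx}\lesssim U$ in type (S) and $e^{-kx}\lesssim U+(\mu b)^k$ in type (F). In type (F) with $j=1$, the claim holds because $g=o(1)$, $e^{-kx}\lesssim(\mu b)^k$ and $U=o(\mu^2b^2)$.

There remains type (S) with $j=1$. We follow the ray up to null infinity, that is, up to $y=0$, where $\Psi=\ell$. On the whole ray,
\[
\sup|\E|=o(b).
\]
Indeed, for $r\leq\eps\sigma$, Lemma \ref{L:duhamel}(a) gives $|\E|\lesssim(\eps+\mu)b$. For $r\geq\eps\sigma$ we use \eqref{char}. In that integral, $v=o(b)$ when $\sigma'/\sigma$ is bounded from below, by Proposition \ref{P:v}(1), and $|v|\lesssim b(\sigma/\sigma')^c$ everywhere.

Let $\gamma=\ell-q(-y_1)=-\varsigma_1^+a\mu^k(1+o(1))$. The function $\tilde g=g^\sharp-\gamma e^{ky}$ vanishes at $y=0$. By \eqref{nonlin},
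\[
|(f'(q)-k^2)\gamma e^{ky}|+|\gamma e^{ky}|^{1+\theta}\lesssim\mu^{k+1/4}e^{k'y}\qquad(y\leq0).
\]
We may thus apply Lemma \ref{L:ode} to $\tilde g$ on $[y_-,0]$, with $\mathsf m=o(b)+C\mu^{k+1/4}e^{k'y}+Cg_2$. For bounded $y$, \eqref{yminus} gives $g_2\lesssim\mu^{k'(1+\theta)}=o(\mu^k)$, and Proposition \ref{P:v}(1) gives $g^\sharp-g=o(b)$. Hence $g=\gamma e^{ky}+o(\mu^k+b)$ near $y_+$. Since $k\geq2$ and $U=\mu^{2k}$, this is \eqref{outer}.

\medskip\noindent\textbf{Step 3.} \emph{Projection on the zero mode.} Let $\chi(y)$ be a cutoff supported in $[y_-,y_+]$, equal to $1$ on $[y_-+1,y_+-1]$, with bounded derivatives. Set
\[
\phi=\chi\,q'(x),\qquad \mathcal P=\int\rho^2\dot\psi\,\phi\,dy .
\]
By \eqref{slice}, $\mathcal P$ is Lipschitz and
\begin{multline}\label{Pprime}
\mathcal P'=(2\nu-1)\mathcal P+\int\rho^2\dot\psi\,\dot\phi-2\nu\int\dot\psi\,(h\phi)_y\\
+\int g\,(\chi''q'+2\chi'q'')-\int R(g)\phi .
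\end{multline}
Proposition \ref{P:v}(2) on compact sets, and the bound $|\dot\psi|\lesssim b\,\mathsf b$ elsewhere, give
\[
\int_{y_-}^{y_+}e^{2x-k|x|}\,|\dot\psi+\omega q'|\,dy=\eps_Kb .
\]
Both $\rho^2$ and $h$ equal $4\mu^2e^{2x}(1+O(\rho^2))$, and $\int e^{2x}q'q''=-M$. Therefore
\begin{gather*}
\mathcal P=-4M\mu^2\omega+\eps_K\mu^2b,\qquad \int\rho^2\dot\psi\,\dot\phi=-4M\mu^2\omega^2+\eps_K\mu^2b^2,\\
-2\int\dot\psi\,(h\phi)_y=8M\mu^2\omega+\eps_K\mu^2b .
\end{gather*}
By \eqref{tail}, \eqref{yminus} and \eqref{outer},
\[
\int g\,(\chi''q'+2\chi'q'')=-2k^2a^2\iota\,U+\eps_K(U+\mu^2b\hb).
\]
In the last term of \eqref{Pprime}, bounded values of $x$ contribute $o(D^2)$, by \eqref{gbound}. Elsewhere, \eqref{nonlin} gives
\[
|R(g)q'|\lesssim e^{-k|x|}\big(g_1^{1+\theta}+g_2^{1+\theta}\big)+e^{-2|x|}g_3^2 .
\]
Since $k'(1+\theta)>k$ and $2k'>k$, we obtain
\[
\int|R(g)\phi|\lesssim\eps_K\delta_+e^{-k(y_+-y_j)}+e^{-k(y_j-y_-)}+\eps_K\mu^2b^2=\eps_K(U+\mu^2b\hb),
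\]
where we used \eqref{yminus} and \eqref{outer}.

Let $\varpi=-\mathcal P/(4M\mu^2)$, and recall that $\dot\mu=(\omega+\nu-1)\mu$. We have proved that
\[
\varpi=\omega+\eps_Kb,\qquad \varpi'+\omega^2+(2\nu-1)\omega=\kappa\iota G+\eps_K(G+b\hb).
\]
Integrating over $I_n$, on which $G$ varies by a bounded factor, gives $G\lesssim b\hb$. The Arzel\`a--Ascoli theorem and a diagonal argument in $K$ and $A$ complete the proof.
\end{proof}

Suppose that $\N_m\lesssim b$ throughout the window. Then the limits $\tilde\omega_j$ and $\tilde G_j$ are bounded on $\R$, because the window can be recentered without changing the constants. In general, $|\tilde\omega_j(s)|\lesssim e^{c|s|}$ in types (S) and (S$_0$).

\subsection{Restriction on the set of indices when $k=2$}

We take $\nu=1$ until further notice.

\begin{lemma}\label{L:k2}
Let $k=2$ and $2\leq m\leq J$. Then $\N_m\lesssim1/\mu_{m-1}$, $\iota_m=+1$ and $\mu_{m-1}\omega_m\to-\sqrt\kappa$. Moreover, for large times,
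\begin{equation}\label{dead}
\mu_m\leq\mu_{m-1}^{200},\qquad |v|\lesssim\mu_{m-1}^{20}\,\w_{m-1}\ \text{ for }r\leq C\lambda_m .
\end{equation}
\end{lemma}

\begin{proof}
We use descending induction on $m$. If $m<J$, then \eqref{dead} for $m+1$ implies \eqref{inner} in all the windows below.

Suppose that $\mu_{m-1}\N_m$ is unbounded. Since $\dot\mu_{m-1}\to0$, Lemma \ref{L:doubling} provides a window of type (F) with $b=\N_m(\tau_n)$ and $b\mu_{m-1}\to\infty$. Then $\omega_j=o(b)$ for $j<m$. By Proposition \ref{P:v}(3), $|\omega_m(\tau_n)|\gtrsim b$, and so $\mu_mb\to0$ by \eqref{omega}. As $G_m=\mu_{m-1}^{-2}=o(b^2)$, the limit $\tilde\omega_m$ is a nonzero bounded solution of $\tilde\omega'+\tilde\omega^2=0$ on $\R$. No such solution exists.

Consequently, every sequence $\tau_n\to\infty$ defines a window of type (F), with $b=1/\mu_{m-1}(\tau_n)$. The limits are bounded solutions of $\tilde\omega'=\kappa\iota_m-\tilde\omega^2$ on $\R$, which forces $\iota_m=+1$. By Lemma \ref{L:riccati}, $\mu_{m-1}\omega_m$ tends to $\sqrt\kappa$ or to $-\sqrt\kappa$. The first case is incompatible with $\mu_m\to0$.

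Finally, \eqref{omega} gives $\frac d{d\tau}\log(\mu_m\mu_{m-1}^{-200})=-(\sqrt\kappa+o(1))/\mu_{m-1}$. This proves the first part of \eqref{dead}. The second part follows, since $\w_m/\w_{m-1}\lesssim(\mu_m/\mu_{m-1})^{1/8}$ for $r\leq C\lambda_m$.
\end{proof}

In particular, $\lambda_{m-1}\frac d{dt}\log\lambda_m\to-2\sqrt\kappa$. This proves the statements on $j\geq2$ in Theorem \ref{T:main}(1). From now on, let $J'=1$ if $k=2$, and $J'=J$ if $k>2$. Condition \eqref{inner} holds at level $J'$ whenever $b\gtrsim1$.

\subsection{The three regimes}

\begin{lemma}\label{L:bounded}
The function $\N_{J'}$ is bounded.
\end{lemma}

\begin{proof}
Otherwise, Lemma \ref{L:doubling} gives a window of type (F) with $b=\N_{J'}(\tau_n)$. After extraction, each active $j$ satisfies either $\mu_jb\to0$ or $\tilde\omega_j\equiv0$. By Proposition \ref{P:v}(3), some $\tilde\omega_j$ is not identically zero. Take the smallest such $j$, and let $\tilde\mu=\exp\int_0^s\tilde\omega_j$. By \eqref{limit}, $\tilde\mu''=\kappa\iota_j\tilde G_j\tilde\mu$. Here $\tilde G_j=0$ if $j=1$, and $\tilde G_j=\tilde G_j(0)\tilde\mu^{k-2}$ if $j\geq2$.

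If $\tilde G_j\equiv0$, then $\tilde\mu$ is affine and positive, hence constant. Otherwise $k>2$, and $\tilde\mu$ is bounded and strictly convex or strictly concave on $\R$. Both cases are contradictory.
\end{proof}

Every sequence $\tau_n\to\infty$ now defines a window of type (S) and level $J'$, with $b=1$. Hence $\omega_j$ and $G_j$ are bounded for $j\leq J'$, and all limits solve
\begin{equation}\label{unit}
\tilde\omega_j'+\tilde\omega_j^2+\tilde\omega_j=\kappa\iota_j\tilde G_j,\qquad \tilde G_1=0,\qquad \tilde G_j'=\big((k-2)\tilde\omega_j-k\tilde\omega_{j-1}\big)\tilde G_j .
\end{equation}

\begin{lemma}\label{L:regimes}
There is $J_0\in\{0,\dots,J'\}$ such that:
\begin{enumerate}
\item $\omega_j\to0$ and $G_j\to0$ for $j\leq J_0$;
\item $\omega_{J_0+1}\to-1$ if $J_0<J'$;
\item for $j=J_0+1+i\leq J'$ with $i\geq1$, one has $\iota_j=+1$, $\omega_j\to-1-\gamma_i$ and $\kappa G_j\to\gamma_i(\gamma_i+1)$.
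\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $j=1$ or that $\omega_{j-1}\to0$. We claim that $G_j\to0$. If not, $j\geq2$ and some limit $\tilde G_j$ is positive. Then $\tilde\mu=\tilde G_j^{1/(k-2)}$ and $\tilde\mu'=\tilde\omega_j\tilde\mu$ are bounded, and $(\tilde\mu'+\tilde\mu)'=\kappa\iota_j\tilde\mu^{k-1}$. Thus $\int_\R\tilde\mu^{k-1}<\infty$, and $\tilde\mu\to0$ at $\pm\infty$. The strictly monotone function $\tilde\mu'+\tilde\mu=(1+\tilde\omega_j)\tilde\mu$ then vanishes at both ends, which is absurd.

By Lemma \ref{L:riccati}, $\omega_j$ tends to $0$ or to $-1$. This defines $J_0$ and proves (1) and (2).

We prove (3) by induction on $i$. Since $\omega_{j-1}\to-1-\gamma_{i-1}$,
\[
(\log G_j)'=(k-2)(\omega_j+1+\gamma_i)+o(1).
\]
If $G_j(\tau_n)\to0$, then $\tilde G_j\equiv0$, so that $\tilde\omega_j$ takes values in $[-1,0]$. At late times, $G_j$ is therefore increasing whenever it is small. Hence $\liminf G_j>0$. For any limit, $\varphi=\tilde G_j^{1/(k-2)}$ is bounded from above and below, and \eqref{unit} becomes
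\[
\varphi''-(2\gamma_i+1)\varphi'+\gamma_i(\gamma_i+1)\varphi=\kappa\iota_j\varphi^{k-1}.
\]
The energy of this oscillator is bounded and has derivative $(2\gamma_i+1)\varphi'^2$. So $\varphi$ tends to a positive equilibrium at both ends. Such an equilibrium exists only if $\iota_j=+1$, and it is then unique. The energy, and therefore $\varphi$, is constant. This proves (3).
\end{proof}

\subsection{End of the proof}

For a bounded function $F\geq0$, let
\[
F^*(\tau)=e^{-c\tau}+\sup_{\tau'\geq\log\sigma_0}e^{-c|\tau-\tau'|}F(\tau').
\]
Then $F(\tau)\leq F^*(\tau_n)e^{c|\tau-\tau_n|}$, and $F^*\to0$ if $F\to0$. Since $F^*(\tau')\leq e^{c|\tau-\tau'|}F^*(\tau)$, we also have
\begin{equation}\label{env}
F\leq CH+o(F^*)\quad\Longrightarrow\quad F^*\lesssim H^* .
\end{equation}

\medskip\noindent\textbf{Step 1.} \emph{The expanding bubbles.} Assume $J_0\geq1$. Take $m=J_0$, $c=\frac1{10}$ and $\mathcal G=\max_{j\leq m}G_j$. We check \eqref{inner} for all $b\geq e^{-c\tau_n}+\mathcal G(\tau_n)$. If $k=2$, it follows from \eqref{dead} and $\mathcal G=\mu_1^2$. If $k>2$, it follows from $|v|\lesssim\w_J$, $\mu_m=t^{o(1)}$ and $\lambda_{m+1}/\lambda_m=t^{-1+o(1)}$.

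Proposition \ref{P:v}(3), with $b=1$, gives $\N_m\to0$. Let $F=\N_m+\mathcal G$, and consider the windows of type (S) with $b=F^*(\tau_n)\to0$. The limits $\tilde G_j$ are constant, and \eqref{limit} reads $\tilde\omega_j'+\tilde\omega_j=\kappa\iota_j\tilde G_j$. The only solution that is $O(e^{c|s|})$ is the constant one. Since the sequence $\tau_n$ is arbitrary,
\[
\omega_j=\kappa\iota_jG_j+o(F^*),\qquad j\leq m .
\]
By Proposition \ref{P:v}(3), $F\leq C\mathcal G+o(F^*)$. As $(\log G_j)'\to0$, we have $\mathcal G^*\lesssim\mathcal G$. So \eqref{env} gives $F^*\lesssim\mathcal G$, and $\omega_j=\kappa\iota_jG_j+o(\mathcal G)$.

By Lemma \ref{L:LV}, $\iota_j=-1$ and $\kappa\tau G_j\to\alpha_j$ for $j\leq J_0$. This means that $\mu_j\sim c_j\tau^{-\alpha_j}$, which is the announced law.

\medskip\noindent\textbf{Step 2.} \emph{The bubble at finite scale.} Assume $J_0<J'$, and let $m=J_0+1$. Then $\lambda_m=t^{o(1)}$ and $\lambda_{m-1}=t^{1-o(1)}$.

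If $k=2$, then $m=1$, and we first need the decay required in type (S$_0$). Work at level $0$, with $\nu=1$ and $c=\frac1{10}$. There is no active index, and \eqref{inner} holds because $\mu_1^{1/8}\leq t^{-1/9}$. Proposition \ref{P:v}(3) gives $\N_0=o(\N_0^*)$, so that $\N_0\lesssim e^{-\tau/10}$ by \eqref{env}. By Lemma \ref{L:duhamel}(a), $|\E|\lesssim\sigma^{-1/10}$. For $K$ large, apply the maximum principle to \eqref{ray} on $[y_1+K,0]$. It yields
\[
|\psi-\ell|\lesssim\sigma^{-1/10}+(\lambda_1/r)^{k'},
\]
as required.

We now pass to the frame $\nu=0$, which changes $\lambda_m$ by a factor $1+o(1)$. By Lemma \ref{L:apriori}, $|\sigma\partial_t\psi|\leq|S\psi|+C$. Hence $\N_m$ is bounded, and $|v|\lesssim1$ for $r\geq\lambda_m$.

If $c$ is small enough, \eqref{inner} holds for all $b\geq e^{-c\tau_n}$. For $k=2$, this follows from Lemma \ref{L:k2}. For $k>2$, it follows from Lemma \ref{L:regimes}(3), which gives $\lambda_{m+1}/\lambda_m=t^{-\gamma_1+o(1)}$ and $(\lambda_{m+1}/\lambda_m)^k\lesssim\mu_{m+1}^2$. We can therefore use windows of type (S$_0$).

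With $b=1$, \eqref{limit} reads $\tilde\omega'=\tilde\omega-\tilde\omega^2$. By Lemma \ref{L:riccati}, $\omega_m=d\log\lambda_m/d\tau$ tends to $0$ or to $1$. The limit is $0$, since $\lambda_m=t^{o(1)}$. Proposition \ref{P:v}(3) then gives $\N_m\to0$.

With $b=\N_m^*(\tau_n)\to0$, \eqref{limit} reads $\tilde\omega'=\tilde\omega$. As $|\tilde\omega|\lesssim e^{c|s|}$, we obtain $\tilde\omega=0$. Hence $\N_m=o(\N_m^*)$, and \eqref{env} gives $|\omega_m|\lesssim e^{-c\tau}$. Thus $\log\lambda_m$ has a finite limit.

\medskip\noindent\textbf{Step 3.} \emph{The collapsing bubbles.} Let $k>2$ and $j=J_0+1+i$ with $i\geq1$. Lemma \ref{L:regimes}(3) states that
\[
4\kappa\,t^2\lambda_j^{k-2}\lambda_{j-1}^{-k}\to\gamma_i(\gamma_i+1).
\]
Starting from $\lambda_{J_0+1}\to\lambda_\infty$, an induction on $i$ gives the remaining laws. The proof of Theorem \ref{T:main} is complete.\qed

\section{Proof of the stable expansion}

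For (WM) and (YM), $f=\phi\phi'$, with $\phi(\psi)=k\sin\psi$ and $\phi(\psi)=1-\psi^2$ respectively. By symmetry, we may assume that $q'=\phi(q)$. Let $\ell=q(+\infty)$. We use the variable $y$ of the frame $\nu=1$ and the hyperbolic time $s=\frac12\log(t^2-r^2)$. Equation \eqref{eq} becomes
\[
\mathsf h\,(\psi_{ss}+\psi_s)=\psi_{yy}-f(\psi),\qquad \mathsf h=\sinh^{-2}y .
\]
In particular, the translates of $q(y)$ are exact solutions \cite{Co}. Let $\|\cdot\|_{\mathsf h}$ be the norm of $L^2(\mathsf h\,dy)$. If $\psi=\ell$ near the light cone, then
\[
\mathcal M(s)=\frac12\|\psi_s\|_{\mathsf h}^2+\frac12\int_{-\infty}^0(\psi_y-\phi(\psi))^2dy\quad\text{satisfies}\quad \mathcal M'=-\|\psi_s\|_{\mathsf h}^2 .
\]

\medskip\noindent\textbf{Step 1.} \emph{The data.} Let $\chi(r)$ be smooth, equal to $1$ for $r\leq\frac12$ and to $0$ for $r\geq\frac34$. At $t=1$, take
\[
\psi_0=\ell+\chi\,\big(q(y-\log\mu_0)-\ell\big),\qquad \psi_1=-r\partial_r\psi_0 .
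\]
As $\mu_0\to0$, the distance from these data to the soliton of scale $2\mu_0$ tends to $0$.

Every point between $\{t=1\}$ and $\{s=0\}$ satisfies $t+r\leq\frac32$ or $t-r\leq\frac23$. In the first region, $\psi=q(y-\log\mu_0)$. The second region depends only on the data in $\{r\geq\frac13\}$, whose energy is $O(\mu_0^{2k})$. Moreover $\psi=\ell$ for $t-r\leq\frac14$. Hence, on $\{s=0\}$,
\[
\mathcal M+\|\psi-q(\cdot-\log\mu_0)\|_{H^1(dy)}^2\lesssim\mu_0^{2k}.
\]
By continuous dependence, the same bound holds for all nearby data equal to $\ell$ for $r\geq\frac34$.

\medskip\noindent\textbf{Step 2.} \emph{Bootstrap.} Write
\[
\psi=\tilde q+g,\qquad \tilde q=q(y-y_1)+\big(\ell-q(-y_1)\big)e^{ky},\qquad \int g\,Z(y-y_1)\,dy=0,
\]
where $Z\in C_c^\infty$ and $\int Zq'=1$. Thus $g\in H_0^1(-\infty,0)$. Let $\mu=e^{y_1(s)}$ and $\omega=y_1'$. We work on an interval where $\|g\|_{H^1}$, $\mu$ and $|\omega|$ are smaller than a small constant.

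The operator $-\partial_y^2+f'(q)$ is nonnegative, with kernel $\R q'$ and essential spectrum $[k^2,\infty)$. It is therefore coercive on the functions orthogonal to $Z$. Since $\psi_y-\phi(\psi)=g'-\phi'(q)g+O(g^2+\mu^ke^{ky})$, we obtain
\[
\mathcal M+\mu^{2k}\approx\|\psi_s\|_{\mathsf h}^2+\|g\|_{H^1}^2+\mu^{2k}.
\]
Differentiating the orthogonality condition gives $\mu|\omega|\lesssim\|\psi_s\|_{\mathsf h}$. As $\partial_{y_1}\tilde q$ vanishes at $y=0$, we have $\|\partial_{y_1}\tilde q\|_{\mathsf h}\lesssim\mu$, and so $\|g_s\|_{\mathsf h}\lesssim\|\psi_s\|_{\mathsf h}$. Furthermore, $\|\tilde q''-f(\tilde q)\|_{L^2}\lesssim\mu^k$.

Let $\mathcal C=\int\mathsf h\,\psi_sg$. Hardy's inequality gives $|\mathcal C|\lesssim\|\psi_s\|_{\mathsf h}\|g\|_{H^1}$, and
\[
\mathcal C'=\int\mathsf h\,\psi_sg_s-\mathcal C+\int(\psi_{yy}-f(\psi))g\leq C\|\psi_s\|_{\mathsf h}^2-C^{-1}\|g\|_{H^1}^2+C\mu^{2k}.
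\]
For small $\eps$, the function $\mathcal F=\mathcal M+\mu^{2k}+\eps\,\mathcal C$ is comparable to $\mathcal M+\mu^{2k}$. It satisfies $\mathcal F'\leq-\eps'\mathcal F+C\mu^{2k}$ for some $\eps'>0$. As long as $|\omega|\leq\eps'/4k$, it follows that $\mathcal F\lesssim\mu^{2k}$. Hence
\[
\|g\|_{H^1}\lesssim\mu^k,\qquad |\omega|\lesssim\mu^{k-1}.
\]
Finally, Gronwall's lemma, started from $y=0$, gives $|\psi-\ell|\lesssim e^{C|y|}\mathcal M^{1/2}$. Evaluating at $y_1$, we find $\mu^{2C}\lesssim\mathcal M\leq\mathcal M(0)$. For small $\mu_0$, these bounds close the bootstrap.

\medskip\noindent\textbf{Step 3.} \emph{Conclusion.} On its domain of existence, $\psi$ is uniformly close to $q(y-y_1(s))$, with $|y_1'|\leq\frac12$. A singularity can form only on the axis, and only by concentration of a bubble \cite{St,JL2}. This is impossible here, so $\psi$ is global. The same estimate shows that $J=1$ and $\lambda_1(t)\gtrsim t^{1/2}$. Theorem \ref{T:main} then gives the rate. Rescaling completes the proof of Theorem \ref{T:exist}.\qed

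\appendix
\section{Study of some differential equations}

\begin{lemma}[Doubling, see \cite{PQS}]\label{L:doubling}
Let $F\geq0$ be locally bounded, with $F(\tau_0)>0$, and let $L>0$. There is $\tau$ such that $|\tau-\tau_0|\leq2L/F(\tau_0)$, $F(\tau)\geq F(\tau_0)$, and $F(\tau')\leq2F(\tau)$ for $|\tau'-\tau|\leq L/F(\tau)$.
\end{lemma}

\begin{proof}
As long as the last property fails, move to a point where it fails. The value of $F$ doubles at each step, and the steps are summable. The process stops because $F$ is locally bounded.
\end{proof}

\begin{lemma}\label{L:riccati}
Let $z$ be continuous on a half-line, let $h$ be a positive function, and let $z_-<z_+$. Assume that, for every $\tau_n\to\infty$, a subsequence of $z(\tau_n+h(\tau_n)\,\cdot\,)$ converges locally uniformly to a bounded solution of $\tilde z'=(z_+-\tilde z)(\tilde z-z_-)$ on $\R$. Then $z$ tends to $z_-$ or to $z_+$.
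\end{lemma}

\begin{proof}
The bounded solutions are the two constants and the solutions increasing from $z_-$ to $z_+$. Suppose that $z$ does not tend to $z_-$. Then, for each small $\eps$, there are times $\tau_n'\to\infty$ with $z(\tau_n')\geq z_+-\eps$.

Suppose that $z$ returns to the level $z_+-2\eps$ after each $\tau_n'$, and let $\tau_n$ be the first return. The limit centered at $\tau_n$ lies below this level for negative times. Hence $(\tau_n-\tau_n')/h(\tau_n)\to0$, which contradicts the uniform convergence. Thus $\liminf z\geq z_+-2\eps$. Since also $\limsup z\leq z_+$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:LV}
Let $G_1,\dots,G_m$ be positive, with $\mathcal G=\max_jG_j\to0$, and with $m=1$ if $k=2$. Assume that $\iota_1=-1$, that $\omega_j=\kappa\iota_jG_j+o(\mathcal G)$, and that
\[
(\log G_1)'=(2k-2)\omega_1,\qquad (\log G_j)'=(k-2)\omega_j-k\omega_{j-1}\quad(j\geq2).
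\]
Then $\iota_j=-1$ and $\kappa\tau G_j\to\alpha_j$ for all $j\leq m$.
\end{lemma}

\begin{proof}
Suppose that $\tau\mathcal G$ is unbounded. Lemma \ref{L:doubling} gives times $\tau_n\to\infty$ such that, with $b_n=\mathcal G(\tau_n)$, the functions $G_j(\tau_n+s/b_n)/b_n$ converge to a nonzero bounded solution on $\R$ of the system without error terms. Its first nonzero component solves $\tilde G'=C\tilde G^2$ with $C\neq0$, which is impossible.

Hence the functions $z_j=\kappa\tau G_j$ are bounded, and $\tau\omega_j=\iota_jz_j+o(1)$. In the variable $\eta=\log\tau$,
\[
\frac{d\log z_1}{d\eta}=1-(2k-2)z_1+o(1),
\]
so $z_1\to\alpha_1$. If $\iota_{j-1}=-1$ and $z_{j-1}\to\alpha_{j-1}$, then
\[
\frac{d\log z_j}{d\eta}=1+k\alpha_{j-1}+(k-2)\iota_jz_j+o(1).
\]
Since $z_j$ is bounded, $\iota_j=-1$, and then $z_j\to\alpha_j$.
\end{proof}

\end{document}
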